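\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\dvol}{\,d\mathrm{vol}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}
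\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\eu}{eu}

\begin{document}

\title[Volume formulae for higher Teichm\"uller theory]{Volume formulae for higher Teichm\"uller theory and the energy functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Wolpert--Mirzakhani formula, which expresses Weil--Petersson volumes as intersection numbers, to Hitchin components of every rank. In higher rank the quotient by the mapping class group has infinite Goldman volume, so a weight is needed. We weight each representation by a Monge--Amp\`ere integral of its energy functional on Teichm\"uller space, and prove that the resulting volume is an explicit tautological intersection number on the moduli space of stable curves. A second formula evaluates the integral of the signed number of equivariant minimal surfaces of bounded area. Both formulae hold for all split simple groups on closed surfaces and on orbifolds with cone points of large enough order, and for positive $\PSL_n(\R)$-representations with unipotent boundary monodromy. In rank two, the second formula gives the volume of the locus of bounded area. The case of closed convex real projective surfaces is a recent theorem of Cao.
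\end{abstract}

\maketitle

\section{Introduction}

This paper computes volumes of moduli spaces in higher Teichm\"uller theory, in every rank. The problem goes back to Labourie and McShane \cite{LM09}. It also motivates the identities of Huang and Sun \cite{HS19}, which are modelled on the identities behind Mirzakhani's volume recursion \cite{Mir07a}. Our main results, Theorems~\ref{thm:A} and~\ref{thm:B}, equate two canonically weighted Goldman volumes with intersection numbers on the moduli space of stable curves. The proofs use harmonic maps rather than McShane identities.

Throughout, $S=S_{g,m}$ is an oriented surface of genus $g$ with $m\geq0$ punctures and $\chi(S)<0$. We write $\T$ for its Teichm\"uller space and $\Mod$ for its pure mapping class group, and we put $d=3g-3+m$ and $E_0=2\pi|\chi(S)|$. Integrals over quotients are orbifold integrals: one passes to a torsion-free subgroup of finite index and divides by the index.

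\subsection{The classical volume formula}

Let $\WP=\sum d\ell\wedge d\tau$ be the Weil--Petersson K\"ahler form, and let $\kappa_l,\psi_i,\lambda_l$ be the usual tautological classes on $\Mb_{g,m}$.

\begin{thm*}[Wolpert \cite{Wol83}, Mirzakhani \cite{Mir07b}]
The moduli space of hyperbolic surfaces of genus $g$ with boundary lengths $L_1,\dots,L_m\geq0$ has volume
\begin{equation}\label{eq:mirz}
\int_{\Mb_{g,m}}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum_iL_i^2\psi_i\Big).
\end{equation}
\end{thm*}

\subsection{Goldman volumes and Cao's formula}

Let $G$ be an adjoint split real simple Lie group of rank $r$, and let $2=k_1<k_2\leq\dots\leq k_r$ be the degrees of its basic invariant polynomials. For $\PSL_n(\R)$ these are $2,\dots,n$. If $m=0$, then $\Hit(S)$ denotes the Hitchin component for $G$ \cite{Hit92}. If $m>0$, we always take $G=\PSL_n(\R)$, and $\Hit(S)$ denotes the space of positive representations with unipotent boundary monodromy \cite{FG06}, which is called $\mathrm{Pos}^u_n(S)$ in \cite{HS19}. We ignore the one case, $\PSL_2(\R)$ on $S_{0,3}$, in which this space is a point. The group $\Mod$ acts properly on $\Hit(S)$ \cite{FG06,Lab08,GW12}, and we put
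\[
\M_G(S):=\Hit(S)/\Mod .
\]
We scale the Killing form so that the principal hyperbolic planes in the symmetric space of $G$ have curvature $-1$; for $\PSL_3(\R)$ this gives half the trace form. The same pairing defines the Goldman symplectic form \cite{Gol84,GHJW97}, whose Liouville measure we denote by $\mathrm{vol}$.

In higher rank the volume of $\M_G(S)$ is infinite \cite{LM09,CJ23}, and one looks for a finite substitute. For $\PSL_3(\R)$, Sun \cite{Sun20} bounded the volumes of several natural subsets and asked for an intersection theory that would play the role of \eqref{eq:mirz}. Li, Liu, Su and Sun obtained polynomial upper bounds for sublevel sets of the Hilbert area (see \cite[\S1.1]{Cao26}). The only exact result that we know of is the following.

\begin{thm*}[Cao \cite{Cao26}]
Let $S$ be closed. The Goldman volume of the set of unmarked convex real projective structures on $S$ of Blaschke area at most $E_0+b$ is a polynomial in $b$. Its coefficients are explicit multiples of the intersection numbers on $\Mb_g$ of powers of $\kappa_1$ with the Segre classes of the bundle of cubic differentials.
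\end{thm*}

Cao identifies $\Hit(S)$ with the bundle of cubic differentials \cite{Lof01,Lab07} and localizes with respect to the rotation of its fibres. This identification expresses the uniqueness of equivariant minimal surfaces, which fails in every rank $r\geq3$ \cite{SS22}. In general, therefore, we have to find both a quantity to integrate and a space on which to localize.

\subsection{The energy functional and the volume polynomials}

\begin{defn}[Energy]
For $\rho\in\Hit(S)$ and $X\in\T$, let $E_\rho(X)$ be the Dirichlet energy of the $\rho$-equivariant harmonic map from the universal cover of $X$ to the symmetric space of $G$ (see \S\ref{sec:hitchin}). Put
\[
\eta_\rho:=\tfrac{i}{2}\partial\bar\partial E_\rho .
\]
\end{defn}

The critical points of $E_\rho$ are the $\rho$-equivariant minimal surfaces, and the critical values are their areas. One has $E_\rho\geq E_0$, and $\eta_\rho$ is a K\"ahler form on $\T$ (see \cite{Tol12,Sle20,CTW25} and Proposition~\ref{prop:horizontal}).

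\begin{defn}[Volume polynomials]
For $k\geq2$, let $Q_k$ be the vector bundle on $\Mb_{g,m}$ whose fibre at $(C;p_1,\dots,p_m)$ is $H^0\big(K_C^k((k-1)\sum p_i)\big)$, where $K_C$ is the dualizing sheaf. Its rank is $(2k-1)(g-1)+(k-1)m$. For a vector bundle $F$, put $\eu_t(F):=\sum_l(-1)^lc_l(F)\,t^{\rk F-l}$. We define
\begin{equation}\label{eq:Z}
Z(s):=\int_{\Mb_{g,m}}\frac{e^{2\pi^2\kappa_1}}{\prod_{j=1}^r\eu_{k_js}(Q_{k_j})},
\qquad
Z_{\min}(s):=\int_{\Mb_{g,m}}\frac{e^{2\pi^2\kappa_1}}{\prod_{j=2}^r\eu_{k_js}(Q_{k_j})}.
\end{equation}
These are polynomials in $1/s$. Replacing each $s^{-l}$ by $(2\pi a)^l/l!$ turns them into polynomials $\widehat Z(a)$ and $\widehat Z_{\min}(a)$.
\end{defn}

\subsection{Volumes for convex real projective $1$-cusped tori}

For $n=3$ and $m>0$, the space $\Hit(S)$ parametrizes the convex real projective structures of finite area \cite{Mar10}. On the $1$-cusped torus our formula reads as follows.

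\begin{thm}[\S\ref{sec:tori}]\label{thm:torus}
For $b\geq0$, the unmarked convex real projective $1$-cusped tori of Blaschke area at most $2\pi+b$ form a set of Goldman volume
\[
\frac{\pi^4b^2}{24}+\frac{\pi^3b^3}{36}.
\]
\end{thm}

\subsection{Volumes in rank two}

In the cases covered by the next theorem, each $\rho$ has a unique equivariant minimal surface. We denote its area by $A(\rho)$.

\begin{thm}[Volumes in rank two, \S\ref{sec:ranktwo}]\label{thm:ranktwo}
Suppose that $G=\PSL_3(\R)$ and $m\geq0$, or that $G$ is $\PSp_4(\R)$ or $G_2$ and $m=0$. Then for every $a\geq0$,
\[
\mathrm{vol}\{\rho\in\M_G(S): A(\rho)\leq E_0+a\}=\widehat Z_{\min}(a).
\]
\end{thm}

For $\PSL_3(\R)$ and $m=0$ this is Cao's theorem, in a different normalization.

\subsection{Volume formulae in arbitrary rank}

In general we do not select a conformal structure for $\rho$. Instead, we average over all conformal structures, using the measure on $\T$ that $E_\rho$ itself provides. For $s>0$, put
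\[
W_s(\rho):=\int_{\T}e^{-2\pi s(E_\rho-E_0)}\,\frac{\eta_\rho^d}{d!}\in(0,\infty].
\]
This is a $\Mod$-invariant function on $\Hit(S)$, and its definition involves no choices.

\begin{thm}[Volume formula, \S\ref{sec:proofA}]\label{thm:A}
For every $G$ and $S$ as above and every $s>0$,
\[
\int_{\M_G(S)}W_s\dvol
=\int_{\Mb_{g,m}}\frac{e^{2\pi^2\kappa_1}}{\prod_{j=1}^r\eu_{k_js}(Q_{k_j})}.
\]
Equivalently, the $\eta_\rho$-volume of the sublevel set $\{E_\rho\leq E_0+a\}\subset\T$ has integral $\widehat Z(a)$ over $\M_G(S)$.
\end{thm}

Our second formula replaces the volume of the sublevel set by its Euler characteristic. When $E_\rho$ is a Morse function, let
\[
\chi_a(\rho):=\sum_X(-1)^{\ind X},
\]
where $X$ runs over the critical points with $E_\rho(X)\leq E_0+a$, and $\ind X$ is the Morse index. For closed $S$ the function $E_\rho$ is proper \cite{Lab08}, so $\chi_a(\rho)$ is the Euler characteristic of $\{E_\rho\leq E_0+a\}$.

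\begin{thm}[Counting minimal surfaces, \S\ref{sec:proofB}]\label{thm:B}
Let $r\geq2$ and $a\geq0$. For almost every $\rho$, the function $E_\rho$ is Morse and the sum defining $\chi_a(\rho)$ is finite. The function $\chi_a$ is integrable, and
\[
\int_{\M_G(S)}\chi_a\dvol=\widehat Z_{\min}(a).
\]
\end{thm}

Thus the rank two formula remains true when minimal surfaces are not unique, provided that they are counted with signs.

\subsection{Cone points}

The $\psi$-classes of \eqref{eq:mirz} appear when the cusps are replaced by cone points. Hitchin components of orbifolds are constructed in \cite{ALS23}.

\begin{thm}[Volume formulae for orbifolds, \S\ref{sec:cone}]\label{thm:cone}
Let $O$ be a closed oriented hyperbolic orbifold of genus $g$, with $m$ cone points of orders $o_i\geq\max\{k_r,3\}$. For every $G$, Theorems~\ref{thm:A} and~\ref{thm:B} hold for $O$, with $E_0=2\pi|\chi(O)|$ and with the class $e^{2\pi^2\kappa_1}$ in \eqref{eq:Z} replaced by
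\[
\exp\Big(2\pi^2\kappa_1+\tfrac12\sum_iL_i^2\psi_i\Big),\qquad L_i^2=-(2\pi/o_i)^2 .
\]
If $r=2$, then so does Theorem~\ref{thm:ranktwo}.
\end{thm}

For $\PSL_3(\R)$, intersection numbers with marked points occur in \cite{Cao26} as auxiliary terms of a recursion. Theorems~\ref{thm:ranktwo} and~\ref{thm:cone} realize them as volumes.

\begin{rmk}
Two things are not achieved here. For $r\geq3$, we do not compute the unweighted volume of the set $\{\inf E_\rho\leq E_0+a\}$. We also do not treat loxodromic boundary monodromy, which is not preserved by the circle action that we use.
\end{rmk}

\subsection{Section overview and reading guide}\mbox{}

\smallskip\noindent
\textsc{\S\ref{sec:prelim}: Preliminary.} We fix notation and state the results that we quote.

\smallskip\noindent
\textsc{\S\ref{sec:goldman}: Properties of the Goldman form.} The product $\T\times\Hit(S)$ carries an indefinite K\"ahler form $\Omega$ and a circle action whose Hamiltonian is the energy. The Liouville measure of $\Omega$ is the measure that occurs in Theorem~\ref{thm:A}. For closed surfaces this geometry is due to Hitchin \cite{Hit87} and to Collier, Toulisse and Wentworth \cite{CTW25}.

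\smallskip\noindent
\textsc{\S\ref{sec:potential}: The energy potential.} We construct a potential for $\Omega$ and bound it uniformly over $\T$.

\smallskip\noindent
\textsc{\S\ref{sec:local}: Localization for families of stable curves.} This is the core of the paper. As in \cite{Cao26}, we localize along the Fuchsian locus, and the difficulty is that this locus is not compact modulo $\Mod$. Cao controls the boundary terms by differentiating a scalar equation in plumbing coordinates. We use a comparison principle from pluripotential theory, which requires no asymptotics for harmonic metrics on degenerating surfaces and therefore works in any rank.

\smallskip\noindent
\textsc{\S\ref{sec:main}: Volume formulae for higher Teichm\"uller space.} We deduce Theorems~\ref{thm:ranktwo}--\ref{thm:cone}.

\smallskip\noindent
\textsc{\S\ref{sec:app}: Applications.} We reduce the volumes to Hodge integrals, compute examples, and relate the extreme coefficients to Weil--Petersson and Masur--Veech volumes.

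\smallskip
Appendix~\ref{sec:cusps} is needed only when $m>0$.

\section{Preliminary}\label{sec:prelim}

\subsection{The Hitchin section}\label{sec:hitchin}

Let $\fg$ be the complexified Lie algebra of $G$. Fix a principal triple $e,x,f$ with $[x,e]=e$, $[x,f]=-f$ and $[e,f]=x$, and let $\fg=\bigoplus\fg_l$ be the eigenspace decomposition of $\operatorname{ad}x$. Our multiple $\pair{\cdot,\cdot}$ of the Killing form is the one with $\pair{x,x}=1$. Choose a basis $e_j\in\fg_{k_j-1}$ of the centralizer of $e$, with $e_1=e$. By Kostant \cite{Kos63}, there are homogeneous invariant polynomials $I_j$ of degree $k_j$ such that $I_j(f+\sum_lq_le_l)=q_j$.

Let $\pr:Q=\bigoplus_jQ_{k_j}\to\T$ be the bundle of differentials over Teichm\"uller space. It is holomorphic, and its rank is $N:=\frac12\dim\Hit(S)$. A point $q=(q_1,\dots,q_r)$ over $X$ defines the Higgs bundle
\[
V=\bigoplus_l\fg_l\otimes K_X^l,\qquad \Phi=\Phi_q=f+\sum_jq_je_j .
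\]
The group $\C^*$ acts on $Q$ by $t\cdot q=(t^{k_j}q_j)_j$. The automorphism of $V$ that multiplies the $l$-th summand by $t^l$ carries $t\Phi_q$ to $\Phi_{t\cdot q}$. We denote by $\xi$ the generator of the action of the unit circle, of period $2\pi$, and by $J$ the complex structure of $Q$.

A \emph{metric} $h$ on $V$ is a smooth field of compact real forms. It determines an adjoint $Y\mapsto Y^*$, a Hermitian norm $\pair{Y,Y^*}^{1/2}$, and a Chern connection $\nabla$ with curvature $R_h$. Any other metric is $he^{\zeta}$ for a section $\zeta=\zeta^*$. For a $V$-valued $(1,0)$-form $\varphi$ we put $\|\varphi\|^2=\|\varphi^*\|^2=i\int_X\pair{\varphi\wedge\varphi^*}$. The metric is \emph{harmonic} if
\begin{equation}\label{eq:hitchin}
R_h+[\Phi\wedge\Phi^*]=0,
\end{equation}
and then $D=\nabla+\Phi+\Phi^*$ is flat. The hyperbolic metric of $X$ induces a metric $h_X$ for which the summands of $V$ are orthogonal. It is harmonic for $q=0$, the holonomy is then the principal Fuchsian representation of $X$, and $\|f\|_{h_X}^2=E_0$.

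\begin{fact}\label{fact:hitchin}
Let $X\in\T$.
\begin{enumerate}
\item Each $\Phi_q$ has a unique harmonic metric $h_q$ at bounded distance from $h_X$.
\item Taking the holonomy of $D$ defines a $\Mod$-equivariant map $\hol:Q\to\Hit(S)$, which is bijective on each fibre of $Q$.
\item Over a cusp of $X$, the flat bundle $(V,D)$ is isomorphic to the flat bundle for $q=0$, by an isomorphism which is bounded and has bounded inverse.
\end{enumerate}
\end{fact}

For $m=0$ this is due to Hitchin \cite{Hit92}. For $m>0$, parts (1) and (3) are Simpson's existence theorem and norm estimates \cite{Sim90}. Biswas, Ar\'es-Gastesi and Govindarajan \cite[\S3]{BAG97} show that each fibre maps bijectively onto a connected component of the space of real representations with regular unipotent boundary monodromy. This component is $\Hit(S)$, because $\Hit(S)$ is connected \cite{FG06} and positivity is open and closed in relative representation varieties \cite{FTWZ26}.

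The metric $h_q$ is an equivariant harmonic map to the symmetric space, of energy
\[
E(q):=\|\Phi_q\|^2_{h_q}=E_{\hol(q)}(X).\qquad\text{We put}\quad H:=E-E_0 .
\]

\begin{lem}\label{lem:smooth}
The metric $h_q$ depends smoothly on $q\in Q$. In a local trivialization of the family of curves which is a holomorphic product near the punctures, all its derivatives are bounded on $X$. If two tangent vectors to $\Hit(S)$ are represented by bounded variations $\dot D_1,\dot D_2$ of $D$, then their Goldman pairing is
\begin{equation}\label{eq:goldman}
-\int_X\pair{\dot D_1\wedge\dot D_2}.
\end{equation}
\end{lem}

The sign in \eqref{eq:goldman} is a convention. For $m=0$ the lemma is standard (see \cite{Gol84,CTW25}), and for $m>0$ we prove it in Appendix~\ref{sec:cusps}. Since $X$ has finite area and arbitrarily short horocycles, the lemma justifies the integrations by parts on $X$ and the differentiations under the integral sign that follow.

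\subsection{Metrics on the moduli space of curves}

The Teichm\"uller norm $|v|_T$ of $v\in T_X\T$ is the infimum of $\sup|\mu|$ over the Beltrami differentials $\mu$ that represent $v$. One may restrict to smooth compactly supported $\mu$, since both infima are dual to the $L^1$ norm on $Q_2=T^*\T$.

\begin{fact}\label{fact:moduli}\mbox{}
\begin{enumerate}
\item \textup{(Goldman \cite{Gol84})} With our normalization, the Goldman form restricts to $\pm\WP$ on the Fuchsian locus.
\item \textup{(Royden \cite{Roy71})} The Teichm\"uller metric is the Kobayashi metric of $\T$.
\item \textup{(Wolpert \cite{Wol90,Wol07}, Freixas i Montplet \cite[\S4]{Fre09})} There is a line bundle on $\Mb_{g,m}$ with first Chern class $\kappa_1$, and a continuous Hermitian metric on it which is smooth on $\M_{g,m}$ and has Chern form $\WP/2\pi^2$ there.
\item \textup{(Masur \cite{Mas76}, Wolpert \cite{Wol90})} In a family of stable pointed curves, the hyperbolic metrics of the fibres have the following locally uniform lower bounds. Near a smooth unmarked point they are at least $c|dz|$. Near a marked point $z=0$, and on the half $|z|\geq|w|$ of a neighbourhood $zw=t$ of a node, they are at least $c|dz|/\big|z\log|z|\big|$.
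\end{enumerate}
\end{fact}

The pointed case of (4) follows from the unpointed case by attaching a fixed elliptic curve at each marked point.

\section{Properties of the Goldman form}\label{sec:goldman}

For closed surfaces, the results of this section are essentially contained in \cite{Hit87} and \cite[Theorems A, C and F]{CTW25}. We give proofs because we need cusps and exact constants.

\subsection{Types and the circle action}

Let $\omega$ be the pullback of the Goldman form by $\hol$. We decompose it by type:
\[
\omega=\Omega+\sigma+\bar\sigma,\qquad \Omega\text{ of type }(1,1),\quad\sigma\text{ of type }(2,0).
\]

\begin{prop}\label{prop:types}\mbox{}
\begin{enumerate}
\item The form $\Omega$ is closed and invariant under the circle action, and $\iota_\xi\Omega=-dH$.
\item We have $\sigma=d\theta$ and $\iota_\xi\sigma=2i\theta$, where $\theta$ is a nonzero constant multiple of the pullback of the tautological $1$-form of $Q_2=T^*\T$.
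\item The form $\Omega$ is positive on the fibres of $Q$, and every tangent vector $v$ satisfies
\begin{equation}\label{eq:lower}
\Omega(v,Jv)\geq-2E\,|\pr_*v|_T^2 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Over a small open subset of $Q$, the bundles $V$ form a holomorphic bundle on the total space of the family of curves, $\Phi$ is holomorphic, and the $h_q$ form a smooth metric. Let $\nabla$ and $R$ be its Chern connection and curvature on the total space.

Let $v$ be a tangent vector at $q$, regarded as a vector of type $(1,0)$. Choose a smooth lift $\hat v$ of $v$ along the fibre $X$, of type $(1,0)$, which near the punctures is holomorphic and tangent to the marked sections. Then $\mu=\bar\partial\hat v$ is a compactly supported Beltrami differential representing $\pr_*v$, and every smooth compactly supported representative arises in this way. Identify the nearby fibres with $X$, to first order, by moving along $\hat v$ and using parallel transport. This keeps the metric constant, and gives the variations
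\[
\dot\nabla=\alpha-\alpha^*,\qquad \dot\Phi=\varphi+\mu\Phi .
\]
Here $\alpha=R(\hat v,\cdot)|_X$ has type $(0,1)$, because $R$ has type $(1,1)$. If $\Phi=Y\,dz$ and $\hat v=\partial_t+w\,\partial_z$ in holomorphic coordinates, then $\varphi=(\nabla_{\hat v}Y+w_zY)\,dz$; no antiholomorphic derivative of $Y$ occurs, because $Y$ is holomorphic. Thus $\alpha$ and $\dot\Phi$ are complex linear in $\hat v$. They are bounded by Lemma~\ref{lem:smooth}.

The pairing \eqref{eq:goldman} is real, whereas a Hermitian and an anti-Hermitian element have imaginary pairing. Therefore
\begin{equation}\label{eq:omega}
\omega(v_1,v_2)=-\int_X\pair{(\alpha_1-\alpha_1^*)\wedge(\alpha_2-\alpha_2^*)}-\int_X\pair{(\dot\Phi_1+\dot\Phi_1^*)\wedge(\dot\Phi_2+\dot\Phi_2^*)} .
\end{equation}
Choosing the lifts complex linearly, we see that $\sigma(v_1,v_2)=-\int\pair{\dot\Phi_1\wedge\dot\Phi_2}$, and that $\Omega$ consists of the terms with exactly one star. In particular,
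\begin{equation}\label{eq:hermitian}
\Omega(v,Jv)=2\big(\|\alpha\|^2+\|\varphi\|^2-\|\mu\Phi\|^2\big).
\end{equation}
Since $\|\mu\Phi\|^2\leq E\sup|\mu|^2$, optimizing over the lift gives \eqref{eq:lower}. If $v$ is vertical, we may take $\mu=0$. Then \eqref{eq:hermitian} is nonnegative, and it can vanish only if $\dot\Phi=0$. In that case each $q_j=I_j(\Phi)$ has derivative zero, so $v=0$. This proves (3).

For $|t|=1$, the harmonic bundle at $t\cdot q$ is isomorphic to $(V,t\Phi_q,h_q)$. The action of $t$ therefore preserves $E$ and $\alpha$, and multiplies $\dot\Phi$ by $t$. Hence $\Omega$, $\sigma$ and $\bar\sigma$ have weights $0$, $2$ and $-2$. Their sum is closed, so each of them is closed.

The vector $\xi$ is represented by the variation $\dot D=i\Phi-i\Phi^*$. As in \eqref{eq:omega},
\[
\omega(\xi,v)=-\int_X\pair{(i\Phi-i\Phi^*)\wedge(\dot\Phi+\dot\Phi^*)}=-dE(v)+2i\theta(v)-2i\bar\theta(v),
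\]
where $\theta(v):=-\frac12\int_X\pair{\Phi\wedge\mu\Phi}$. As $\pair{\Phi,\Phi}=2\pair{f,e}q_2=2q_2$, the form $\theta$ is as described in (2), and it has weight $2$. Comparing weights gives $\iota_\xi\Omega=-dE$ and $\iota_\xi\sigma=2i\theta$. Finally, Cartan's formula gives $2i\sigma=d\iota_\xi\sigma=2i\,d\theta$.
\end{proof}

\begin{cor}\label{cor:product}
The map $(\pr,\hol):Q\to\T\times\Hit(S)$ is a diffeomorphism. For $q\neq0$, the function $\tau\mapsto H(e^\tau\cdot q)$ has positive derivative, and $H(q)>0$.
\end{cor}

\begin{proof}
The form $\theta$ vanishes on each fibre, so $\omega=\Omega$ is nondegenerate there. Hence $\hol$ restricts to a bijective immersion on each fibre. The real scaling is generated by $-J\xi$, and $dH(-J\xi)=\Omega(\xi,J\xi)>0$ away from the zero section, on which $H=0$.
\end{proof}

\subsection{The Liouville measure}

\begin{prop}\label{prop:horizontal}
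Identify $Q$ with $\T\times\Hit(S)$.
\begin{enumerate}
\item On each leaf $\T\times\{\rho\}$ we have $\partial E_\rho=2i\theta$. In particular, $X$ is a critical point of $E_\rho$ if and only if $q_2=0$.
\item The form $\eta_\rho$ is K\"ahler, and
\begin{equation}\label{eq:liouville}
\frac{\Omega^{N+d}}{(N+d)!}=(-1)^d\,\frac{\omega^N}{N!}\wedge\frac{\eta_\rho^d}{d!}.
\end{equation}
\item The restriction of $\Omega$ to the zero section is $-\WP$, and the zero section is $\Omega$-orthogonal to the fibres.
\end{enumerate}
\end{prop}

\begin{proof}
The leaves lie in the kernel of $\omega$. On a leaf, $\iota_\xi\omega=0$ therefore gives $dE_\rho=2i\theta-2i\bar\theta$. The restriction of $\theta$ has type $(1,0)$ for the complex structure of $\T$, and (1) follows. It also follows that, on a leaf,
\begin{equation}\label{eq:leaf}
\Omega=-d(\theta+\bar\theta)=-\ddb E_\rho=-2\eta_\rho .
\end{equation}

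For $v\in T_X\T$, let $v^h$ be the lift that is $\Omega$-orthogonal to the fibre; it is complex linear in $v$. Write the lift tangent to the leaf as $\tilde v=v^h+u(v)$, with $u(v)$ vertical. Since $\sigma$ vanishes on the fibres, every vertical vector $w$ satisfies
\[
0=\omega(\tilde v,w)=\Omega(u(v),w)+2\operatorname{Re}\sigma(v^h,w).
\]
As $\sigma$ is complex bilinear, this gives $u(Jv)=-Ju(v)$. It also gives $u(v)\neq0$ for $v\neq0$, because $\sigma(v^h,w)$ is a nonzero multiple of the pairing of $v$ with the $Q_2$-component of $w$. Put $u=u(v)$. Then
\[
0=\omega(\tilde v,J\tilde v)=\Omega(v^h,Jv^h)+\Omega(u,Ju),
\]
while \eqref{eq:leaf} gives
\[
-2\eta_\rho(v,Jv)=\Omega(v^h+u,Jv^h-Ju)=\Omega(v^h,Jv^h)-\Omega(u,Ju).
\]
Hence $\eta_\rho(v,Jv)=\Omega(u,Ju)=-\Omega(v^h,Jv^h)$. So $\eta_\rho$ is positive, and $\Omega$ is the orthogonal sum of $-\eta_\rho$ and its restriction to the fibre. That restriction agrees with $\omega$, which proves (2).

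The circle fixes the zero section and has no zero weight on the fibres, so the two are $\Omega$-orthogonal. Thus $\Omega$ is negative on the zero section. It equals $\omega$ there, and Fact~\ref{fact:moduli}(1) gives (3).
\end{proof}

\section{The energy potential}\label{sec:potential}

\begin{defn}[Energy potential]
For $q\in Q$, put
\[
\Psi(q):=2\int_0^1H(t\cdot q)\,\frac{dt}{t}.
\]
\end{defn}

The function $H(t\cdot q)$ is smooth on $[0,1]\times Q$ and vanishes at $t=0$, so $\Psi$ is smooth. It is nonnegative, and invariant under the circle and under $\Mod$. From now on we omit pullbacks by bundle projections from the notation.

\begin{lem}\label{lem:potential}
We have $\Omega=-\WP+\ddb\Psi$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:types}(1), $\iota_{-J\xi}\Omega=-dH\circ J$, so the Lie derivative of $\Omega$ along $-J\xi$ is $2\ddb H$. The maps $\delta_t(q)=t\cdot q$ are holomorphic, and hence $t\frac{d}{dt}\delta_t^*\Omega=2\ddb(H\circ\delta_t)$. Integrate from $0$ to $1$, and note that $\delta_0^*\Omega=-\WP$ by Proposition~\ref{prop:horizontal}(3).
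\end{proof}

The next bounds are uniform in $X$. Together with \eqref{eq:lower}, they are all that we need to know about harmonic metrics on degenerating surfaces.

\begin{prop}\label{prop:bounds}
There are constants $c,C>0$, depending only on $G$, such that
\[
E(q)\geq c\sum_j\int_X|q_j|^{2/k_j}
\qquad\text{and}\qquad
\Psi(q)\leq C\sum_j\int_X|q_j|_{\mathrm{hyp}}^2\,dA_{\mathrm{hyp}} .
\]
\end{prop}

\begin{proof}
All compact real forms of $\fg$ are conjugate, so $|I_j(Y)|\leq C\pair{Y,Y^*}^{k_j/2}$ with one constant for all of them. Applying this to $\Phi$ gives the first bound.

For the second bound, we first claim that the harmonic metric satisfies
\begin{equation}\label{eq:topological}
i\int_X\pair{[x,\Phi]\wedge\Phi^*}=-E_0 .
\end{equation}
By \eqref{eq:hitchin}, the left side equals $-i\int\pair{x,R_{h_q}}$. The section $x$ of $V$ is holomorphic, and $R_{h_q}-R_{h_X}$ is $\bar\partial$ of a bounded $(1,0)$-form. So the integral is independent of $q$. At $q=0$ it equals $-\|f\|^2_{h_X}=-E_0$.

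Let $M$ be Donaldson's functional \cite{Don85,Sim88} on the metrics $h_Xe^\zeta$, where $\zeta$ is bounded together with its derivatives. It is characterized by $M(h_X)=0$ and $\frac{d}{d\tau}\big|_0M(he^{\tau\zeta})=i\int\pair{\zeta,R_h}$. Put
\[
M_q(h):=M(h)+\|\Phi_q\|_h^2 .
\]
The first variation of $M_q$ is $i\int\pair{\zeta,R_h+[\Phi\wedge\Phi^*]}$, and its second derivative along $he^{\tau\zeta}$ is $\|\bar\partial\zeta\|^2+\|[\zeta,\Phi]\|^2\geq0$. Hence $h_q$ minimizes $M_q$.

Now let $q(\tau)=e^\tau\cdot q$, so that $\frac{d}{d\tau}\Phi=\Phi+[x,\Phi]$. Because $h_{q(\tau)}$ is a critical point, only the variation of $\Phi$ contributes to the following derivative, and \eqref{eq:topological} gives
\[
\frac{d}{d\tau}M_{q(\tau)}(h_{q(\tau)})=2\operatorname{Re}\Big(i\int_X\pair{(\Phi+[x,\Phi])\wedge\Phi^*}\Big)=2H(q(\tau)).
\]
Integrating over $(-\infty,0]$, we obtain
\[
\Psi(q)=M_q(h_q)-E_0\leq M_q(h_X)-E_0=\Big\|\sum_jq_je_j\Big\|^2_{h_X}.\qedhere
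\]
\end{proof}

\section{Localization for families of stable curves}\label{sec:local}

\subsection{Statement and structure of proof}

Let $\Bb$ be a smooth connected projective variety, and let $B\subset\Bb$ be the complement of a simple normal crossings divisor. Suppose that $\Bb$ carries a family of stable $m$-pointed curves of genus $g$ which is smooth over $B$. Let $F_j\subset Q_{k_j}$ be holomorphic subbundles over $\Bb$, not all zero, and put $F=\bigoplus F_j$. Being $\Mod$-invariant, $\Omega$, $H$ and $\Psi$ pull back to the total space $F|_B$, to which we give the complex orientation.

\begin{thm}[Localization]\label{thm:local}
For $s>0$,
\begin{equation}\label{eq:local}
\int_{F|_B}e^{-2\pi sH}e^{\Omega}=(-1)^{\dim B}\int_{\Bb}\frac{e^{2\pi^2\kappa_1}}{\prod_j\eu_{k_js}(F_j)},
\end{equation}
and the left side converges absolutely. The integral of $e^\Omega$ over $\{H\leq a\}$ is obtained from the right side by replacing each $s^{-l}$ with $(2\pi a)^l/l!$.
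\end{thm}

The proof has three steps.
\begin{description}
\item[Step 1] We prove \eqref{eq:local} for a model pair $(\Omega^0,H^0)$ which is smooth over $\Bb$.
\item[Step 2] We reduce both pairs by the circle action at a level $a$, and show that the two reduced forms differ by $\ddb$ of a function of at most $\log\log$ growth.
\item[Step 3] We use this bound and \eqref{eq:lower} to show that the two reduced forms have the same volume.
\end{description}

\subsection{Step 1: the smooth model}

By Fact~\ref{fact:moduli}(3), we may write $\WP=\varpi+\ddb w$ on $B$, where $\varpi$ is a smooth closed $(1,1)$-form on $\Bb$ representing $2\pi^2\kappa_1$, and $w$ is bounded. Choose smooth Hermitian metrics $|\cdot|_0$ on the $F_j$ over $\Bb$, with curvatures $R_j$, and put
\[
\Psi^0:=\sum_j|q_j|_0^2,\qquad H^0:=\sum_jk_j|q_j|_0^2,\qquad \Omega^0:=-\varpi+\ddb\Psi^0 .
\]
Then $\frac{d}{d\tau}\Psi^0(e^\tau\cdot q)=2H^0(e^\tau\cdot q)$ and $\iota_\xi\Omega^0=-dH^0$.

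At a point of $\Bb$, choose holomorphic frames that are orthonormal to first order. Over this point, $\ddb|q_j|_0^2$ is the flat form $i\sum dq\wedge d\bar q$ on the fibre minus $(iR_jq_j,q_j)_0$. The integral of $e^{-2\pi sH^0}e^{\Omega^0}$ along the fibre is therefore Gaussian, as in \cite{MQ86}, and equals
\[
e^{-\varpi}\prod_j\det\Big(k_js+\frac{iR_j}{2\pi}\Big)^{-1}.
\]
Changing the signs of $\varpi$ and of all the $R_j$ multiplies the top-degree part by $(-1)^{\dim B}$. By Chern--Weil theory, \eqref{eq:local} holds for $(\Omega^0,H^0)$.

\subsection{Step 2: reduction}

We use the Poincar\'e-type metrics of \cite{CG72}. Let $z_l$ be defining sections of the components of $\Bb\setminus B$, with smooth norms such that $y_l:=-\log|z_l|^2\geq1$, and put
\[
\Lambda:=1+\sum_l\log y_l .
\]
This is a proper function on $B$. We have $-\ddb\log y_l=i\partial y_l\wedge\bar\partial y_l/y_l^2-\ddb y_l/y_l$, and $\ddb y_l$ extends smoothly to $\Bb$. So if $\Theta_0$ is a sufficiently large K\"ahler form on $\Bb$, then
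\begin{equation}\label{eq:poincare}
\Theta_\tau:=\Theta_0-\tau\,\ddb\Lambda\ \geq\ \tfrac12\Theta_0+\tau\sum_l\frac{i\partial y_l\wedge\bar\partial y_l}{y_l^2}\qquad(0\leq\tau\leq2).
\end{equation}
Near the boundary, $\Theta:=\Theta_1$ is comparable to the Poincar\'e metric on a product of discs and punctured discs. It has finite volume, and $d\Lambda$ and $\ddb\Lambda$ are bounded with respect to it. By Fact~\ref{fact:moduli}(2) and the distance-decreasing property of the Kobayashi metric,
\begin{equation}\label{eq:royden}
|v|_T^2\leq C\,\Theta(v,Jv)\qquad\text{for all }v\in TB .
\end{equation}

Put $[q]:=\max_j|q_j|_0^{1/k_j}$, so that $[t\cdot q]=|t|\,[q]$.

\begin{lem}\label{lem:uniform}
There are constants $c,C>0$ such that, on $F|_B$, we have $E(q)\geq c[q]^2$, and $\Psi(q)\leq C$ whenever $[q]\leq e^{-\Lambda}$.
\end{lem}

\begin{proof}
On the compact set $\{[q]=1\}\subset F$, which includes differentials on nodal curves, the function $\sum_j\int|q_j|^{2/k_j}$ takes values in $(0,\infty]$. It is lower semicontinuous by Fatou's lemma, so it has a positive lower bound. The first claim follows by homogeneity and Proposition~\ref{prop:bounds}.

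For the second claim, by Proposition~\ref{prop:bounds} it suffices to show that
\[
\sup_X|q_j|_{\mathrm{hyp}}\leq Ce^{k_j\Lambda}|q_j|_0 .
\]
Cover the total space of the family by finitely many charts as in Fact~\ref{fact:moduli}(4), and suppose that $|q_j|_0=1$. Near a smooth unmarked point, $|q_j|_{\mathrm{hyp}}$ is bounded. Near a marked point, $q_j=O(|z|)(dz/z)^{k_j}$, and again $|q_j|_{\mathrm{hyp}}$ is bounded. On the half $|z|\geq|w|$ of a chart $zw=t$, we have $q_j=O(1)(dz/z)^{k_j}$, so
\[
|q_j|_{\mathrm{hyp}}\leq C\big|\log|z|\big|^{k_j}\leq C\big|\log|t|\big|^{k_j}.
\]
Here $t$ is a local holomorphic function on $\Bb$ that does not vanish on $B$. Hence $|\log|t||\leq C\sum y_l\leq C'e^\Lambda$.
\end{proof}

Let $\Pb:=(F\setminus0)/\C^*$. This is a compact complex orbifold, fibred over $\Bb$ in weighted projective spaces. Let $p$ be its dimension, and let $P$ be its part over $B$. Fix $a>0$, and for $q\neq0$ in $F|_B$ put
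\[
\Psi_a(q):=\min_{\tau\in\R}\big(\Psi(e^\tau\cdot q)-2a\tau\big).
\]
The $\tau$-derivative of the bracket is $2H(e^\tau\cdot q)-2a$. By Corollary~\ref{cor:product} and Lemma~\ref{lem:uniform}, it has a unique zero, which is nondegenerate. So $\Psi_a$ is smooth, and $P$ is the quotient of the level set $\{H=a\}$ by the circle. Since $\Psi_a(t\cdot q)=\Psi_a(q)+a\log|t|^2$, the form
\[
\Omega_a:=-\WP+\ddb\Psi_a
\]
descends to $P$.

At every point of $\{H=a\}$, the functions $\Psi_a$ and $\Psi$ have the same differential. Hence $\bar\partial\Psi_a$ and $\bar\partial\Psi$ have the same restriction to this level set, and by Lemma~\ref{lem:potential} so do $\Omega_a$ and $\Omega$. Thus $\Omega_a$ is the reduction of $\Omega$ at level $a$. If $\vartheta$ is a $1$-form with $\vartheta(\xi)=1$, then contraction with $\xi$ shows that $\Omega^{p+1}/(p+1)!=dH\wedge\vartheta\wedge\Omega^p/p!$. As in \cite{DH82}, the pushforward of $\Omega^{p+1}/(p+1)!$ by $H$ is therefore
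\begin{equation}\label{eq:DH}
2\pi\Big(\int_P\frac{\Omega_a^p}{p!}\Big)\,da .
\end{equation}
More precisely, this holds with absolute values on both forms, and it holds as written wherever those integrals are finite.

The same construction applies to the model, over all of $\Bb$. It gives a function $\Psi^0_a$, a smooth form $\Omega^0_a=-\varpi+\ddb\Psi_a^0$ on $\Pb$ which is positive along the fibres, and the analogue of \eqref{eq:DH}. The function $\Psi^0_a-a\Psi^0_1$ descends to $\Pb$, so the cohomology class of $\Omega^0_a$ is an affine function of $a$.

\begin{lem}\label{lem:reduced}
On $P$ we have $\Omega_a=\Omega^0_a+\ddb\phi_a$, where $\phi_a$ is smooth and $|\phi_a|\leq C_a\Lambda$. Moreover, $\Omega_a\geq-C(E_0+a)\Theta$, with $C$ independent of $a$.
\end{lem}

\begin{proof}
Take $\phi_a=\Psi_a-\Psi^0_a-w$. This function is $\C^*$-invariant, so we may estimate it where $[q]=1$. There $\Psi^0_a$ and $w$ are bounded. Taking $\tau=-\Lambda$ in the definition of $\Psi_a$, and using Lemma~\ref{lem:uniform}, gives $\Psi_a\leq C+2a\Lambda$. The minimizing $\tau$ satisfies $ce^{2\tau}\leq E_0+a$ by the same lemma. Since $\Psi\geq0$, we get $\Psi_a\geq-a\log\big((E_0+a)/c\big)$.

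Every tangent vector of $P$ lifts to a vector $v$ such that both $v$ and $Jv$ are tangent to $\{H=a\}$. For this lift $\Omega_a(v,Jv)=\Omega(v,Jv)$, so the last claim follows from \eqref{eq:lower} and \eqref{eq:royden}.
\end{proof}

\subsection{Step 3: comparison of volumes}

The next lemma adapts the comparison principle for Monge--Amp\`ere masses \cite{BT82,BEGZ10} to indefinite forms.

\begin{lem}\label{lem:mass}
Let $\beta$ be a smooth closed real $(1,1)$-form on $\Pb$ which is positive along the fibres. Let $\phi$ be a smooth function on $P$ such that $|\phi|\leq C\Lambda$ and $\beta+\ddb\phi\geq-C\Theta$. Then for every $t\in\R$ the form $(\beta+\ddb\phi+t\Theta)^p$ is integrable on $P$, and
\[
\int_P(\beta+\ddb\phi+t\Theta)^p=\int_{\Pb}(\beta+t\Theta_0)^p .
\]
\end{lem}

\begin{proof}
Both integrands are polynomials in $t$ of degree at most $p$. By Lagrange interpolation, it suffices to treat large $t$. Write $\gamma(u):=\beta+t\Theta_0+\ddb u$, and consider
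\[
u_1:=-(t+C+1)\Lambda,\qquad u_2:=\phi-t\Lambda,\qquad u_3:=-(t-C-1)\Lambda .
\]
For large $t$, all three forms $\gamma(u_l)$ are nonnegative. For $\gamma(u_2)=\beta+\ddb\phi+t\Theta$ this is the hypothesis. The other two equal $\beta+t\Theta_\tau$ with $\tau=1\pm(C+1)/t$. By \eqref{eq:poincare} they are at least $\beta+\frac t2\Theta_0$, which is positive for large $t$ because $\beta$ is positive along the fibres.

We claim that
\begin{equation}\label{eq:sandwich}
\int_P\gamma(u_1)^p\leq\int_P\gamma(u_2)^p\leq\int_P\gamma(u_3)^p .
\end{equation}
Let $l\in\{1,2\}$ and $\nu>0$. Let $u$ be a regularized maximum of $u_l$ and $u_{l+1}-\nu$, equal to the true maximum wherever the two functions differ by more than $1$. Then $u$ is smooth and $\gamma(u)\geq0$. Since $u_l-u_{l+1}\leq-\Lambda$ and $\Lambda$ is proper, $u=u_{l+1}-\nu$ outside a compact set. Stokes' theorem gives $\int\gamma(u)^p=\int\gamma(u_{l+1})^p$. On the other hand, $u=u_l$ on open sets that exhaust $P$ as $\nu\to\infty$. This proves \eqref{eq:sandwich}.

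It remains to show that both outer terms in \eqref{eq:sandwich} equal $\int\gamma(0)^p$. Give $P$ the sum of $\Theta$ and a smooth Hermitian metric on $\Pb$; this metric has finite volume. For $l\in\{1,3\}$ we have $\gamma(u_l)^p-\gamma(0)^p=d\epsilon$, where
\[
\epsilon=i\bar\partial u_l\wedge\sum_{j=0}^{p-1}\gamma(u_l)^j\wedge\gamma(0)^{p-1-j}.
\]
Both $\epsilon$ and $d\epsilon$ are bounded. Let $\chi$ be a smooth compactly supported function on $\R$ which equals $1$ near $0$. Since $d\Lambda$ is bounded,
\[
\int_Pd\epsilon=\lim_{\nu\to\infty}\int_P\chi(\Lambda/\nu)\,d\epsilon=-\lim_{\nu\to\infty}\frac1\nu\int_P\chi'(\Lambda/\nu)\,d\Lambda\wedge\epsilon=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemmas~\ref{lem:reduced} and~\ref{lem:mass}, for all $a>0$ and $t\in\R$,
\begin{equation}\label{eq:equal}
\int_P(\Omega_a+t\Theta)^p=\int_{\Pb}(\Omega^0_a+t\Theta_0)^p .
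\end{equation}
The right side is a polynomial in $a$ and $t$. For $t=2C(E_0+a)$, Lemma~\ref{lem:reduced} gives $-(\Omega_a+t\Theta)\leq\Omega_a\leq\Omega_a+t\Theta$, and hence $|\Omega_a^p|\leq(\Omega_a+t\Theta)^p$. So $\int_P|\Omega_a^p|$ is bounded by a polynomial in $a$, and \eqref{eq:DH} gives absolute convergence.

For $t=0$, equations \eqref{eq:equal} and \eqref{eq:DH} show that the pushforward of $e^\Omega$ by $H$ equals the pushforward of $e^{\Omega^0}$ by $H^0$, and that it has polynomial density. Now \eqref{eq:local} follows from Step 1. The last assertion follows by inverting the Laplace transform.
\end{proof}

\section{Volume formulae for higher Teichm\"uller space}\label{sec:main}

The stack $\Mb_{g,m}$ has a finite cover by a projective variety. Resolving singularities, we obtain a pair $(\Bb,B)$ as in \S\ref{sec:local} with $\Bb$ generically finite over $\Mb_{g,m}$. Both sides of \eqref{eq:local} are multiplied by the degree. So Theorem~\ref{thm:local} holds over $\Mb_{g,m}$ itself, for any sum of some of the $Q_{k_j}$.

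\subsection{The Monge--Amp\`ere weight}\label{sec:proofA}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $F=Q$. By Corollary~\ref{cor:product}, $Q/\Mod$ fibres over $\M_G(S)$ with fibre $\T$. The form $\omega^N\wedge\eta_\rho^d$ is positive for the complex orientation of $Q$. By \eqref{eq:liouville} and Fubini's theorem,
\[
\int_{Q/\Mod}e^{-2\pi sH}e^\Omega=(-1)^d\int_{\M_G(S)}W_s\dvol .
\]
By Theorem~\ref{thm:local}, the left side is $(-1)^dZ(s)$. The same argument applies with the indicator function of $\{H\leq a\}$ in place of $e^{-2\pi sH}$.
\end{proof}

\subsection{Minimal surfaces}\label{sec:proofB}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $Q'=\bigoplus_{j\geq2}Q_{k_j}$, a connected manifold of complex dimension $N$. By Proposition~\ref{prop:horizontal}(1), the fibre of $\hol:Q'\to\Hit(S)$ over $\rho$ is the critical set of $E_\rho$. Since $\theta$ vanishes on $Q'$, we have $\omega=\Omega$ there.

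Choose global real coordinates on $\T$, and consider the map $\T\times\Hit(S)\to\R^{2d}$ given by $(X,\rho)\mapsto d_XE_\rho$. On each fibre of $Q$ it is a real linear isomorphism applied to the quadratic differential. So it is a submersion, with zero set $Q'$. At a point of $Q'$, its derivative along $\T$ is the Hessian of $E_\rho$. By linear algebra, the projection $Q'\to\Hit(S)$ is a local diffeomorphism exactly where this Hessian is nondegenerate, and its Jacobian then has sign $\varepsilon(-1)^{\ind X}$. Here $\Hit(S)$ has the symplectic orientation, and $\varepsilon=\pm1$ compares the complex orientation of $Q'$ with its orientation as a zero set. As $Q'$ is connected, $\varepsilon$ is constant.

We evaluate $\varepsilon$ on the zero section. By Proposition~\ref{prop:horizontal}(3), $\Omega^N$ is nonzero there and has sign $(-1)^d$. So the critical point is nondegenerate, and it has index $0$ because $H\geq0$. Hence $\varepsilon=(-1)^d$.

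By Sard's theorem, $E_\rho$ is Morse for almost every $\rho$. By the change of variables formula, the number of critical points with $H\leq a$ has integral $\int_{\{H\leq a\}}|\Omega^N|/N!$, taken in $Q'/\Mod$. This is finite by Theorem~\ref{thm:local}. The same formula with signs gives
\[
\int_{\M_G(S)}\chi_a\dvol=(-1)^d\int_{\{H\leq a\}}\frac{\Omega^N}{N!}=\widehat Z_{\min}(a).\qedhere
\]
\end{proof}

\subsection{Rank two}\label{sec:ranktwo}

\begin{proof}[Proof of Theorem~\ref{thm:ranktwo}]
In these cases $\hol:Q'\to\Hit(S)$ is a bijection. For $m=0$ this is due to Loftin \cite{Lof01} and Labourie \cite{Lab07,Lab17}. For $m>0$ it follows from \cite{Mar10} and the theorem of Benoist and Hulin \cite{BH13} that convex projective structures of finite area correspond bijectively to punctured Riemann surfaces with a cubic differential having poles of order at most $2$. Their correspondence is $\hol$, up to a constant rescaling of the cubic differential. Indeed, the Blaschke metric induces a harmonic metric on $V$ in the same way that the hyperbolic metric induces $h_X$ \cite{Lab07}. The two conformal metrics have bounded ratio \cite{BH13}, so this harmonic metric is $h_q$.

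A smooth bijection between connected manifolds of the same dimension is a homeomorphism, so its Jacobian does not change sign. By the previous proof, $\chi_a$ is then almost everywhere the indicator function of $\{A\leq E_0+a\}$.
\end{proof}

\subsection{Cone points}\label{sec:cone}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Write $O=\Sigma/\Gamma$, where $\Sigma$ is a closed surface and $\Gamma$ is a finite group. The Teichm\"uller space and the Hitchin component of $O$ are the fixed loci of $\Gamma$ in those of $\Sigma$ \cite{ALS23}. The energy and the Goldman form of $O$ are those of $\Sigma$ divided by $|\Gamma|$. The diffeomorphism of Corollary~\ref{cor:product} for $\Sigma$ is $\Gamma$-equivariant, and so is the bijection of \S\ref{sec:ranktwo} when $r=2$. Both restrict to the fixed loci, where the proofs of Proposition~\ref{prop:horizontal} and of the three preceding theorems apply unchanged. It remains to evaluate the right side of \eqref{eq:local}.

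The stack of admissible $\Gamma$-covers is proper \cite{ACV03}. So we may choose $\Bb$, generically finite over $\Mb_{g,m}$, such that its family $\mathcal C$ of stable pointed curves has an admissible cover $\mathcal Y\to\mathcal C$ extending $\Sigma\to O$. Let $P_i\subset\mathcal C$ be the marked sections, and put $K_{\log}=K_{\mathcal C/\Bb}+\sum P_i$. The relative dualizing sheaf of $\mathcal Y$ is the pullback of $K_{\log}-\sum P_i/o_i$. This has positive degree on every component of every fibre, because $o_i\geq3$. So $\mathcal Y$ is a family of stable curves. As $K_{\log}\cdot P_i=0$ and $P_i^2$ pushes forward to $-\psi_i$,
\[
\kappa_1(\mathcal Y)=|\Gamma|\Big(\kappa_1-\sum_i\psi_i/o_i^2\Big).
\]
The $\Gamma$-invariant $k$-differentials on $\mathcal Y$ are the $k$-differentials on $\mathcal C$ with poles of order at most $\lfloor k(1-1/o_i)\rfloor$ along $P_i$. For $k\leq o_i$ this order is $k-1$. Hence $F_j:=Q_{k_j}(\mathcal Y)^\Gamma$ is isomorphic to $Q_{k_j}(\mathcal C)$.

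Apply Theorem~\ref{thm:local} to $\mathcal Y$ and these $F_j$, with $s/|\Gamma|$ in place of $s$. By homogeneity, dividing both $\Omega$ and $H$ by $|\Gamma|$ has the sole effect of replacing $\kappa_1(\mathcal Y)$ by $\kappa_1(\mathcal Y)/|\Gamma|$ in \eqref{eq:local}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Reduction to Hodge integrals}

By the Grothendieck--Riemann--Roch formula of Mumford and Chiodo \cite{Chi08}, for $l\geq1$ the class $l!\operatorname{ch}_l(Q_k)$ exceeds the corresponding class of the Hodge bundle by $(1^l+\dots+(k-1)^l)\kappa_l$. Together with Mumford's relation among the $\lambda_l$, this gives the known identity \cite{CMS23,GLN23,Cao26}
\begin{equation}\label{eq:hodge}
\frac{1}{\eu_t(Q_k)}=t^{-\rk Q_k}\Big(\sum_{l=0}^g\frac{\lambda_l}{t^l}\Big)\exp\Big(\sum_{l\geq1}\frac{1^l+\dots+(k-1)^l}{l\,t^l}\,\kappa_l\Big).
\end{equation}
All our volumes are thus Hodge integrals, and Faber's algorithm \cite{Fab99} computes them recursively from the Witten--Kontsevich theorem.

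\subsection{The $1$-cusped torus}\label{sec:tori}

On $\Mb_{1,1}$ both $\kappa_1$ and $\lambda_1$ have degree $1/24$, so $c_1(Q_k)$ has degree $(k^2-k+2)/48$. For $G=\PSL_n(\R)$, Theorem~\ref{thm:A} becomes
\[
\int_{\M_G(S_{1,1})}W_s\dvol=\Big(\frac{\pi^2}{12}+\frac{1}{48s}\sum_{k=2}^n\frac{k^2-k+2}{k}\Big)\prod_{k=2}^n(ks)^{1-k}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
For $n=3$ and $q\in Q'$, the summands of $V$ are orthogonal for $h_q$, and the Blaschke area is $A_B=\|f\|^2_{h_q}$. Equation~\eqref{eq:topological} reads $-A_B+2(E-A_B)=-E_0$, so $H=\frac32(A_B-E_0)$. We have
\[
Z_{\min}(s)=\frac{\pi^2}{12}(3s)^{-2}+\frac16(3s)^{-3}.
\]
Apply Theorem~\ref{thm:ranktwo} with $a=3b/2$, which replaces $(3s)^{-l}$ by $(\pi b)^l/l!$.
\end{proof}

\subsection{Genus two}

On $\Mb_2$ we have $\lambda_2=\lambda_1^2/2$ and \cite{Fab99}
\[
(\kappa_1^3,\ \lambda_1\kappa_1^2,\ \lambda_1^2\kappa_1,\ \lambda_1^3,\ \kappa_1\kappa_2,\ \lambda_1\kappa_2,\ \kappa_3)=\tfrac{1}{2880}\big(43,\ 19,\ 7,\ 1,\ 12,\ 6,\ \tfrac52\big).
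\]
For $G=\PSp_4(\R)$ we use \eqref{eq:hodge} with $k=4$. With $y=\pi a/2$, Theorem~\ref{thm:ranktwo} gives
\[
\mathrm{vol}\{A\leq4\pi+a\}=\frac{1}{2880}\Big(\frac{172\pi^6}{3}\,\frac{y^7}{7!}+554\pi^4\,\frac{y^8}{8!}+1951\pi^2\,\frac{y^9}{9!}+2487\,\frac{y^{10}}{10!}\Big).
\]

\subsection{Weil--Petersson and Masur--Veech volumes}

For every $G$, the product $Z(s)\prod_j(k_js)^{\rk Q_{k_j}}$ tends to the Weil--Petersson volume of $\M_{g,m}$ as $s\to\infty$. For orbifolds it tends to the value of Mirzakhani's polynomial \eqref{eq:mirz} at $L_i^2=-(2\pi/o_i)^2$.

Theorem~\ref{thm:A} has content even for $G=\PSL_2(\R)$, where $W_s$ is a function on $\M_{g,m}$. The coefficient of the highest power of $1/s$ in $Z(s)$ is then a multiple of the top Segre number of $Q_2$. By Chen, M\"oller and Sauvaget \cite{CMS23}, this number is an explicit multiple of the Masur--Veech volume of the principal stratum of quadratic differentials. The Weil--Petersson integral of $W_s$ thus interpolates between the two classical volumes.

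\appendix

\section{Harmonic metrics on cusped surfaces}\label{sec:cusps}

We prove Lemma~\ref{lem:smooth} for $m>0$.

\subsection*{Smooth dependence}

Over a small ball in $Q$, choose holomorphic fibre coordinates $z$ centred at the punctures, and a smooth trivialization of the family which preserves them near the punctures. Choose a smooth family of conformal metrics equal to $|dz|/\big|z\log|z|\big|$ near the punctures, and let $h'$ be the induced metrics on $V$. Each $h'$ is at bounded distance from $h_X$. Identify the Hermitian bundles $(V,h')$ with one another, using the identity near the punctures.

Fix $0<\gamma<1$. Let $C^{l,\gamma}$ be the Banach space of Hermitian sections whose H\"older norms on unit discs in the universal cover are uniformly bounded. In a cusp, $q_j=O(|z|)(dz/z)^{k_j}$. So $\Phi_q$ and its derivatives in the parameters are bounded, along with all their covariant derivatives, and $\Phi_q-f$ tends to zero in the cusps. Equation~\eqref{eq:hitchin} for $h=h'e^\zeta$ is therefore the vanishing of a smooth map from the product of the ball with $C^{l+2,\gamma}$ to $C^{l,\gamma}$.

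The solution $h_q$ is bounded and has bounded curvature. By interior regularity \cite[Proposition~1]{BS94} and the Schauder estimates, it lies in every $C^{l,\gamma}$. Up to a constant factor, the linearization at $h_q$ is
\[
L\zeta=\nabla^*\nabla\zeta+U\zeta,
\]
where $U$ is a bounded self-adjoint endomorphism and $\pair{U\zeta,\zeta}$ is a positive multiple of $|[\Phi,\zeta]|^2$.

The centralizer of $f$ consists of nilpotent elements, so it contains no nonzero element that is Hermitian for any metric. Since $h_q$ is bounded and $\Phi-f\to0$, compactness gives $U\geq c>0$ outside a compact set. Choose a compactly supported function $\chi\geq0$ with $U+\chi\geq c$ everywhere. By the maximum principle on an exhaustion and the Schauder estimates, $L+\chi:C^{l+2,\gamma}\to C^{l,\gamma}$ is surjective. It is injective by integration by parts. Multiplication by $\chi$ is a compact operator between these spaces, so $L$ is Fredholm of index zero.

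If $L\zeta=0$, then integration by parts gives $\nabla\zeta=0$ and $U\zeta=0$. Hence $\zeta$ vanishes in the cusps, and so everywhere. Thus $L$ is invertible. The implicit function theorem, together with the uniqueness in Fact~\ref{fact:hitchin}(1), shows that $h_q$ is a smooth function of $q$ with values in each $C^{l,\gamma}$.

\subsection*{The Goldman pairing}

The peripheral conjugacy classes are constant on $\Hit(S)$, so in each cusp $\dot D_1=Du_1$ and $\dot D_2=Du_2$ for some sections $u_1,u_2$. The Goldman pairing is the cup product on parabolic cohomology \cite{GHJW97}. If $X_\delta$ denotes $X$ truncated along horocycles of length $\delta$, it equals
\[
-\int_{X_\delta}\pair{\dot D_1\wedge\dot D_2}+\int_{\partial X_\delta}\pair{u_1,\dot D_2}.
\]
Since $\dot D_2$ is exact on $\partial X_\delta$, we may replace $u_1$ by any other primitive of $\dot D_1$ on $\partial X_\delta$. It suffices to find a primitive that is bounded independently of $\delta$, for then the boundary term is $O(\delta)$.

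By Fact~\ref{fact:hitchin}(3), we may work with the flat bundle for $q=0$. In a suitable unitary frame along a horocycle, with arc length $\tau\in\R/\delta\mathbb Z$, the connection is $d+n\,d\tau$, where $n$ is a nilpotent matrix independent of $\delta$. The equation for a primitive is $u'+nu=O(1)$, which gives $u(\tau)=e^{-\tau n}u(0)+O(\delta)$. Periodicity gives $(1-e^{-\delta n})u(0)=O(\delta)$, and hence $nu(0)=O(1)$. After subtracting a constant section in the kernel of $n$, we have $u(0)=O(1)$, and so $u=O(1)$. This proves \eqref{eq:goldman}.\qed

\bigskip
\noindent\textbf{Note on indexing.} The components of $q=(q_1,\dots,q_r)$ are indexed by position, so the quadratic differential is $q_1$. In the identity $\pair{\Phi,\Phi}=2\pair{f,e}q_2=2q_2$ in the proof of Proposition~\ref{prop:types}, and in Proposition~\ref{prop:horizontal}(1), the subscript refers to the degree instead: there $q_2$ means the quadratic differential, that is, the component of $q$ in $Q_2$.

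\end{document}
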